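\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\D}{\mathcal D}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal C}
\newcommand{\eps}{\varepsilon}

\title{Suppression of blow-up by external forcing\\
in the three-dimensional Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that an additive force, with no other change in the equations, prevents
blow-up of large solutions of the Navier--Stokes equations on the three-torus.
For every ball of initial data in $H^s$, $s>1/2$, there is one time-independent
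trigonometric polynomial force for which all solutions are global, smooth, and
converge exponentially to a steady flow. The force can be taken arbitrarily
small in a scaling-critical norm. Its profile does not depend on the data, and
we give a range of intensities and wave numbers in which it works. We deduce
that a mean-zero additive white noise on finitely many modes keeps all these
solutions smooth up to any prescribed time, with probability as close to one as
desired. Earlier results of this type add a transport, Coriolis or similar term
to the equations.
\end{abstract}

\section{Introduction}

We consider the incompressible Navier--Stokes equations
\begin{equation}\label{NS}
\partial_tu+(u\cdot\nabla)u=\Delta u-\nabla\pi+g+f,\qquad
\nabla\cdot u=0,\qquad u(0)=u_0,
\end{equation}
on $\mathbb T^3=(\R/2\pi\Z)^3$. The viscosity is scaled to one, and all vector
fields are divergence-free with zero mean. The initial value $u_0$ and the
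decaying force $g(t,x)$ are given data, which may be large; the case $g=0$ is
included. The forcing $f$ is at our disposal. It will be either the steady force
\begin{equation}\label{steady}
f=-\Delta U+P\nabla\cdot(U\otimes U),\qquad U(x)=\gamma W(Nx),
\end{equation}
or the white noise
\begin{equation}\label{noise}
f=\sum_{j=1}^J\varphi_j(x)\,\dot B_j(t).
\end{equation}
Here $P$ is the Leray projection, $W$ and $\varphi_j$ are trigonometric
polynomials, and the $B_j$ are independent Brownian motions. The parameters
$\gamma>0$ and $N\in\mathbb N$ are the intensity and the wave number.

The problem is whether such a forcing can exclude singularities. For a single
datum and a time-dependent force this is trivial, because one can prescribe the
solution. We ask for one force, steady or purely random, that serves a whole
ball of large data. In informal terms, the answers are these.

{\it Steady case:} If $W$ is suitably chosen and $N^{2/3}\ll\gamma\ll N^{5/7}$,
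then all solutions from the ball are global and tend to $U$.

{\it Random case:} For a suitable noise \eqref{noise}, with high probability no
solution from the ball blows up before a prescribed time.

Regularization of \eqref{NS} by additive noise is a long-standing question. The
works \cite{DD,FR} construct Markov families of weak solutions for such noise,
but do not exclude blow-up. The closest positive result is due to Flandoli and
Luo \cite{FL}. They obtain global regularity with high probability, for data in
a ball, after adding a random transport term to the vorticity equation. That
term is not a force, and it lacks the stretching that a real small-scale
velocity would produce. A deterministic time-dependent transport term, which
works outside a small set of data, is constructed in \cite{FHLN}. Transport
noise combined with weak hyperviscosity is treated in \cite{Ag}, a large
Coriolis term in \cite{BMN,FM}, and prescribed drifts in scalar equations in
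\cite{IXZ}. To our knowledge, no such result was available when the only
modification of the equations is an additive force, deterministic or random.

Our starting point is the treatment of degenerate forcing by Recke, Samoilenko,
Tkachenko and Yanchuk \cite{RSTY}. If the average of a rapidly oscillating force
vanishes, its intensity may be large. The dynamics is then governed by the first
non-vanishing higher average, which a second averaging analyzes further. We
apply this idea to oscillations in space. The averages of first and second order
vanish, and the third one has size
\begin{equation}\label{beta}
\beta=\gamma^3/N^2 .
\end{equation}
We choose $W$ so that this term is purely dispersive and has no three-wave
resonances. For large $\beta$, a second averaging then removes the nonlinearity.

A first-order effective term of this form is known in physics as the anisotropic
kinetic alpha effect of Frisch, She and Sulem \cite{FSS}. It is usually studied
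as a source of instability, as is its magnetic counterpart; see \cite{CAB,CSV}.
Regularization by fast non-resonant waves is the mechanism of Babin, Mahalov and
Nicolaenko \cite{BMN}. The production of a force on one Fourier mode from two
other modes is familiar from control theory \cite{AS}. We work in the critical
space of Lei and Lin \cite{LL}.

Section~\ref{s:main} states the results. Section~\ref{s:av} carries out the
averaging in space, and Section~\ref{s:prop} constructs the profile $W$. The
averaged system is studied in Section~\ref{s:inv} and the noise in
Section~\ref{s:noise}. Section~\ref{s:proofs} completes the proofs, and
Sections~\ref{s:ex1} and~\ref{s:ex2} contain examples.

\section{Main results}\label{s:main}

Write $a\odot b=a\otimes b+b\otimes a$, and let $P_p$ be the orthogonal
projection onto $p^\perp$. Dot products of complex vectors are bilinear, and
matrices carry the operator norm. Let $X^s$ be the space of divergence-free
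fields with zero mean and $\|u\|_s=\sum_p|p|^s|\hat u(p)|<\infty$. The data
$(u_0,g)$ belong to the Banach space $E$ with norm
\[
\|(u_0,g)\|_E=\|u_0\|_{-1}+\int_0^\infty e^{t/2}\|g(t)\|_{-1}\,dt .
\]
For time-dependent vector or matrix fields we use the norms
\[
\|u\|_Z=\sum_p\|e^{t/2}\hat u(t,p)\|_{L^2(0,\infty)},\qquad
\|\tau\|_{Z^1}=\sum_p\|e^{t/2}\hat\tau(t,p)\|_{L^1(0,\infty)} .
\]
A subscript $T$ indicates the interval $(0,T)$. The Cauchy--Schwarz inequality
and the definitions give
\begin{equation}\label{prod}
\|u\otimes v\|_{Z^1}\le\|u\|_Z\|v\|_Z,\qquad
\|(0,P\nabla\cdot\tau)\|_E\le\|\tau\|_{Z^1}.
\end{equation}
Put
\[
Y_0(u_0,g)=e^{t\Delta}u_0+\int_0^te^{(t-s)\Delta}g(s)\,ds,\qquad
\D\tau=-\int_0^te^{(t-s)\Delta}P\nabla\cdot\tau(s)\,ds .
\]
A \emph{regular solution} of \eqref{NS} on $[0,T]$ is a solution $u\in Z_T$ of
\begin{equation}\label{mild}
u=Y_0(u_0,g+f)+\D(u\otimes u).
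\end{equation}
For the noise, the contribution of $f$ is the stochastic convolution. Regular
solutions are unique by Lemma~\ref{l:pert} below. They are continuous in
$X^{-1}$ and belong to the Ladyzhenskaya--Prodi--Serrin class
$L^2(0,T;L^\infty)$. A solution is \emph{global} if it is regular for all $T$.

A \emph{profile} is a real, divergence-free trigonometric polynomial
$W=\sum_{\kappa\ne0}W_\kappa e^{i\kappa\cdot x}$. It defines a real linear map
$\alpha=\alpha(W)$ from vectors to symmetric matrices,
\begin{equation}\label{alpha}
\alpha w=-\sum_{\kappa+\kappa'+\kappa''=0}
\frac{w\cdot\kappa}{|\kappa|^2|\kappa''|^2}\,
W_{\kappa''}\odot P_{\kappa''}\big[(W_\kappa\cdot\kappa')W_{\kappa'}
+(W_{\kappa'}\cdot\kappa)W_\kappa\big],
\end{equation}
where the sum runs over ordered triples of frequencies of $W$. For $p\ne0$
define an operator on the plane $p^\perp$ by
\[
\Sigma(p)w=P_p\big((\alpha w)p\big).
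\]
We call $W$ \emph{dispersive} if every $\Sigma(p)$ is symmetric. We call a
dispersive profile \emph{non-resonant} if
\begin{equation}\label{nonres}
\mu+\mu'\ne\mu''
\end{equation}
whenever $p,p'\in\Z^3$ are linearly independent and $\mu,\mu',\mu''$ are
eigenvalues of $\Sigma(p)$, $\Sigma(p')$, $\Sigma(p+p')$ respectively.

Let $Y_\beta(u_0,g)$ be the solution of the linear averaged equation
\begin{equation}\label{lin}
\partial_tv=\Delta v-\beta P\nabla\cdot(\alpha v)+g,\qquad v(0)=u_0 .
\end{equation}
Its propagator on the mode $p$ is $e^{-t|p|^2}e^{-i\beta t\Sigma(p)}$. For a
dispersive profile the second factor is unitary.

\subsection{Steady case}

\begin{theorem}\label{t:main}
Non-resonant profiles exist. Let $W$ be one of them, let $\K\subset E$ be
compact, and let $\eta>0$. There are $c_1,c_2>0$ such that, whenever
\begin{equation}\label{window}
c_1N^{2/3}\le\gamma\le c_2N^{5/7},
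\end{equation}
equation \eqref{NS} with the force \eqref{steady} has a global regular solution
for every $(u_0,g)\in\K$. With $\beta$ from \eqref{beta}, it satisfies
\begin{equation}\label{concl}
\|u-U-Y_\beta(u_0,g)\|_Z\le\eta,\qquad \|u(t)-U\|_{-1}\le C_*e^{-t/2}.
\end{equation}
The constant $C_*$ depends only on $W$, $\gamma$, $\eta$ and $\K$.
\end{theorem}

The range \eqref{window} is non-empty for all large $N$. The initial value is
not assumed to be close to $U$: the force itself builds up the flow $U$.

\begin{corollary}\label{c:main}
Let $s>1/2$, $\sigma>8/3$ and $R,\eta>0$. Let $g$ be smooth and vanish for large
$t$. There is a time-independent trigonometric polynomial $f$ with
$\|f\|_{-\sigma}<\eta$ that has the following property. For every $u_0$ with
$\|u_0\|_{H^s}\le R$, the strong solution of \eqref{NS} exists for all time, is
smooth for $t>0$, and converges exponentially in $X^{-1}$ to a steady flow that
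does not depend on $u_0$.
\end{corollary}

The Navier--Stokes scaling leaves $\|f\|_{-3}$ invariant, so the force is small
in a critical norm and even in some subcritical ones. It is large in $L^2$, and
it depends on $R$. In particular, the corollary does not decide the regularity
problem for $f=0$.

The next theorem describes the lower boundary of the range \eqref{window}.

\begin{theorem}\label{t:limit}
Let $W$ be dispersive, $N\to\infty$ and $\gamma^3/N^2\to\beta_0\in[0,\infty)$.
Let $(u_0,g)\in E$, and suppose that
\[
\partial_tv+P\nabla\cdot(v\otimes v)=\Delta v-\beta_0P\nabla\cdot(\alpha v)+g,
\qquad v(0)=u_0,
\]
has a mild solution $v\in Z_T$. Then for large $N$ equation \eqref{NS} with the
force \eqref{steady} has a regular solution on $[0,T]$, and $u-U\to v$ in $Z_T$.
\end{theorem}

For $\gamma=o(N^{2/3})$ the limit is \eqref{NS} with $f=0$. Thus $2/3$ is the
exact exponent at which the force starts to act. We do not claim that $5/7$ is
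optimal.

\subsection{Random case}

\begin{theorem}\label{t:noise}
Let $\K\subset E$ be compact, and let $T,\eta>0$. There are real,
divergence-free trigonometric polynomials $\varphi_1,\dots,\varphi_J$ with zero
mean, and an event of probability at least $1-\eta$, on which the following
holds for all $(u_0,g)\in\K$ simultaneously.

1. Equation \eqref{NS} with the noise \eqref{noise} has a regular solution on
$[0,T]$.

2. If $T\ge T_0(\K)$ and the noise is switched off at time $T$, this solution is
global.

\noindent The number $J$ is bounded by an absolute constant, and the frequencies
of the $\varphi_j$ can be taken arbitrarily high.
\end{theorem}

The theorem applies, for example, to a ball of $H^1$ with $g=0$, which is the
class of data in \cite{FL}. We make no statement about a noise that acts for all
time on an infinite time interval.

\section{Averaging}\label{s:av}

In this section $W$ is a dispersive profile, and constants $C$ depend only on
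$W$. Put
\[
\eps=\gamma/N,\qquad \beta=\eps^3N,\qquad \vartheta=(1+\beta)^2\eps .
\]
Integration in time of each Fourier mode gives
\begin{equation}\label{Ybound}
\|Y_\beta\|_{E\to Z}\le1\ \ \text{for all }\beta,\qquad \|\D\|_{Z^1\to Z}\le1 .
\end{equation}
In the same way, on the mode $p\neq 0$,
\begin{equation}\label{gain}
\|\D\|_{Z\to Z}\le\frac2{|p|},\qquad \|\D\|_{Z^1\to Z^1}\le\frac2{|p|},\qquad
\|Y_0\|_{E\to Z^1}\le\frac2{|p|}.
\end{equation}
The operator $\D$ annihilates the mode $p=0$. All operators below are causal:
the output up to time $t$ depends only on the input up to time $t$. Their bounds
therefore hold on every interval $(0,T)$ with the same constants.

For $(v_0,F)\in E$, let $Y_U(v_0,F)$ be the solution of the equation linearized
at $U$,
\begin{equation}\label{linU}
v=Y_0(v_0,F)+Av,\qquad Av=\D(U\odot v).
\end{equation}
On a time interval of length $\delta$, the norm of $\D$ in $Z$ is at most
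$e^{\delta/2}\sqrt\delta$. Hence \eqref{linU} has a unique solution in $Z_T$ for
each finite $T$.

\begin{proposition}\label{p:av}
There is $\vartheta_0>0$ such that $\|Y_U-Y_\beta\|_{E\to Z}\le C\vartheta$
whenever $\vartheta\le\vartheta_0$.
\end{proposition}

\begin{proof}
We work on $(0,T)$ and obtain bounds independent of $T$. Let
$\|(v_0,F)\|_E\le1$, and put $y=Y_0(v_0,F)$, $v=Y_U(v_0,F)$ and
$\bar v=Y_\beta(v_0,F)$.

\emph{Step 1: elimination of the high modes.}
Let $\chi$ be the projection onto the low modes $|p|\le N/4$. Put
$\chi'=I-\chi$, $H=\chi'A$ and $v_l=\chi v$. Multiplication by $U$ shifts
frequencies by non-zero elements of $N\Z^3$, so $\chi A\chi=0$. By
\eqref{Ybound} and \eqref{gain},
\[
\|H\|_{Z\to Z}+\|H\|_{Z^1\to Z^1}\le C\eps,\qquad
\|A\|_{Z\to Z}+\|A\|_{Z^1\to Z}\le C\eps N,\qquad
\|\chi'y\|_{Z^1}\le 8/N .
\]
For small $\vartheta_0$ we can solve the high-mode part of \eqref{linU}:
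\begin{equation}\label{high}
\chi'v=(I-H)^{-1}(\chi'y+Hv_l).
\end{equation}
Substitution into the low-mode part gives
\begin{equation}\label{low}
v_l=\chi y+\chi A(I-H)^{-1}\chi'y+\chi AHv_l+\chi AH^2v_l
+\chi AH^3(I-H)^{-1}v_l .
\end{equation}
We estimate the second term on the right through $Z^1$; its norm in $Z$ is at
most $C\eps$. The norm of the last term is at most
$C\eps^4N\|v_l\|_Z=C\beta\eps\|v_l\|_Z$.

The other two terms are treated by the Laplace transform in time. The operator
$\D$ has the symbol
\[
K_\lambda(k)\tau=-\frac{iP_k(\tau k)}{\lambda+|k|^2}.
\]
By Plancherel's theorem, a convolution operator that preserves each Fourier mode
has norm in $Z$ at most the supremum of its symbol over the modes and over
$\operatorname{Re}\lambda=-1/2$. On this line, and for $|k|\ge1$, we have
$|\lambda+|k|^2|\ge c(|\lambda|+|k|^2)$. Therefore
\begin{equation}\label{symb}
|K_\lambda(k)|\le\frac C{|k|+|\lambda|^{1/2}},\qquad
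|\nabla_kK_\lambda(k)|\le\frac C{|k|^2},\qquad
|K_\lambda(k)-K_0(k)|\le\frac{C|\lambda|^{1/2}}{|k|^2}.
\end{equation}
Since $W_\kappa\cdot\kappa=0$, we also have
\begin{equation}\label{first}
K_\lambda(N\kappa)(W_\kappa\odot w)
=-\frac{iN(w\cdot\kappa)}{\lambda+N^2|\kappa|^2}\,W_\kappa .
\end{equation}

\emph{Step 2: the second-order average vanishes.}
Two shifts return a low mode to a low mode only if they are opposite. So
$\chi AH\chi$ preserves each low mode $p$, and its symbol is
\[
w\mapsto(\eps N)^2K_\lambda(p)\sum_\kappa
W_{-\kappa}\odot K_\lambda(p+N\kappa)(W_\kappa\odot w).
\]
Replace $p+N\kappa$ by $N\kappa$. By \eqref{first}, the terms with $\kappa$ and
$-\kappa$ then cancel, because $W_{-\kappa}\odot W_\kappa$ is even in $\kappa$.
By \eqref{symb}, the replacement costs at most
$C(\eps N)^2|p|^{-1}|p|N^{-2}$. Thus $\|\chi AH\chi\|_{Z\to Z}\le C\eps^2$.

\emph{Step 3: the third-order average.}
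Three shifts return a low mode to a low mode only if
$\kappa+\kappa'+\kappa''=0$. In that case both intermediate modes are high. The
symbol of $\chi AH^2\chi$ on a low mode $p$ is therefore
\[
w\mapsto(\eps N)^3K_\lambda(p)\sum_{\kappa+\kappa'+\kappa''=0}
W_{\kappa''}\odot K_\lambda(p-N\kappa'')
\big[W_{\kappa'}\odot K_\lambda(p+N\kappa)(W_\kappa\odot w)\big].
\]
For every frequency $\kappa$ of $W$, \eqref{symb} gives
\[
|K_\lambda(p+N\kappa)-N^{-1}K_0(\kappa)|\le C(|p|+|\lambda|^{1/2})N^{-2}.
\]
Make this replacement in the two inner factors. By \eqref{first} and
\eqref{alpha}, the sum becomes $N^{-2}\alpha w$. By the first bound in
\eqref{symb}, the error in the symbol is at most $C\eps^3$. Hence
\[
\|\chi AH^2v_l-\beta\D(\alpha v_l)\|_Z\le C\eps^3\|v_l\|_Z .
\]

\emph{Step 4: comparison.}
We have shown that
\[
v_l=\chi y+\beta\D(\alpha v_l)+r,\qquad
\|r\|_Z\le C(1+\beta)\eps\,(1+\|v_l\|_Z).
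\]
The function $\chi\bar v$ solves the same equation with $r=0$. The inverse of
$I-\beta\D\alpha$ has the symbol
\[
I-i\beta\Sigma(p)\big(\lambda+|p|^2+i\beta\Sigma(p)\big)^{-1}.
\]
Its norm is at most $C(1+\beta)$, because $\Sigma(p)$ is symmetric and
$|\Sigma(p)|\le C|p|$. Consequently
$\|v_l-\chi\bar v\|_Z\le C\vartheta(1+\|v_l\|_Z)$. For small $\vartheta_0$ this
and \eqref{Ybound} give $\|v_l\|_Z\le2$ and
$\|v_l-\chi\bar v\|_Z\le C\vartheta$.

For the high modes, \eqref{high} gives $\|\chi'(v-y)\|_Z\le C\eps$. Moreover
$\|\chi'(\bar v-y)\|_Z=\beta\|\chi'\D(\alpha\bar v)\|_Z\le C\beta/N=C\eps^3$.
\end{proof}

\section{Properties of the averaged operator}\label{s:prop}

We now construct a non-resonant profile. Three rules follow directly from
\eqref{alpha}.

(i) For $a\in\R$ and $m\in\mathbb N$, the profile $aW(mx)$ has the tensor
$a^3m^{-2}\alpha(W)$.

(ii) If $O$ is orthogonal, then $OW(O^Tx)$ has the tensor
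$w\mapsto O(\alpha(W)O^Tw)O^T$. If $O$ is rational, a dilation as in (i) makes
the frequencies integer again.

(iii) For profiles $W_1,W_2$ and large $m$, the tensor of $W_1(x)+W_2(mx)$ is
the sum of the tensors of the two summands. Indeed, no triple of frequencies
with sum zero can then involve both summands.

By (i) and (iii), the tensors of all profiles form a real linear space.

\begin{lemma}\label{l:triad}
For every unit vector $e\in\mathbb Q^3$ there is a profile for which
\begin{equation}\label{Se}
\Sigma(p)=\Sigma^e(p):=(e\cdot p)\,\big(3I-2P_pe\otimes P_pe\big)
\quad\text{on }p^\perp .
\end{equation}
\end{lemma}

\begin{proof}
Let $e_1,e_2,e_3$ be the standard basis, and let $\Pi$ be the orthogonal
projection onto the $(x_1,x_2)$-plane. For vectors in this plane write
$k^\perp=(-k_2,k_1)$ and $k\times l=k^\perp\cdot l$. Take
\begin{equation}\label{W0}
W_0=2\sum_{j=1}^3\kappa_j^\perp\cos(\kappa_j\cdot x),\qquad
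\kappa_1=(1,2),\quad\kappa_2=(1,-2),\quad\kappa_3=(-2,0).
\end{equation}
The triples with sum zero are the permutations of
$\pm(\kappa_1,\kappa_2,\kappa_3)$, and both signs contribute equally to
\eqref{alpha}. If $k+l+m=0$, then
\[
P_m\big[(k^\perp\cdot l)l^\perp+(l^\perp\cdot k)k^\perp\big]
=(k\times l)\,\frac{|k|^2-|l|^2}{|m|^2}\,m^\perp .
\]
This expression is symmetric in $k$ and $l$. Summing over the cyclic
permutations $(k,l,m)$ of $(\kappa_1,\kappa_2,\kappa_3)$, we find
\[
\alpha(W_0)w=-4(\kappa_1\times\kappa_2)\sum\frac{|k|^2-|l|^2}{|m|^4}
\Big(\frac{w\cdot k}{|k|^2}+\frac{w\cdot l}{|l|^2}\Big)m^\perp\otimes m^\perp .
\]
Here $\kappa_1\times\kappa_2=-4$, and the term with $m=\kappa_3$ vanishes. The
other two terms give, in the $(x_1,x_2)$-block,
\[
\alpha(W_0)w=\frac{16}{25}\left[
-\frac{3w_1+4w_2}{10}\begin{pmatrix}4&-2\\-2&1\end{pmatrix}
+\frac{3w_1-4w_2}{10}\begin{pmatrix}4&2\\2&1\end{pmatrix}\right].
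\]
All other entries are zero. Equivalently,
\begin{equation}\label{a0}
\alpha(W_0)w=\tfrac{32}{125}\big[\,3\,e_2\odot\Pi w-8\,(w\cdot e_2)\Pi\,\big].
\end{equation}

Complete $e$ to a rational orthonormal basis $e,e',e''$. For $e\ne e_2$ one can
use the reflection that exchanges $e$ and $e_2$. By (ii), we may replace $e_2$
by $e$ in \eqref{a0}, and $\Pi$ by the projection onto either of the planes
spanned by $e,e'$ and by $e,e''$. These two projections add up to
$I+e\otimes e$. Adding the two tensors and rescaling, we obtain a profile with
\[
\alpha w=3\,e\odot w-2(w\cdot e)\,e\otimes e-8(w\cdot e)I .
\]
For $w\perp p$ this gives \eqref{Se}.
\end{proof}

\begin{lemma}\label{l:nonres}
There is a non-resonant profile.
\end{lemma}

\begin{proof}
Rational unit vectors are dense in the sphere. We can therefore choose ten of
them, $b_1,\dots,b_{10}$, whose third tensor powers form a basis of the
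symmetric trilinear forms on $\R^3$. By Lemma~\ref{l:triad}, for every
$c\in\R^{10}$ there is a dispersive profile with $\Sigma=\sum_jc_j\Sigma^{b_j}$.
We show that it is non-resonant for almost every $c$.

Put $Q=\sum_jc_jb_j^{\otimes3}$. Up to a multiple of the identity, $\Sigma(p)$
is the restriction of the form $-2Q(p,\cdot,\cdot)$ to $p^\perp$. Its
eigenvalues are thus
\[
\ell_p(c)\pm|L_pc|,
\]
where $\ell_p$ is a linear functional and $L_p:\R^{10}\to\R^2$ is the linear map
that gives the traceless part. Every symmetric form on $p^\perp$ occurs as such
a restriction, so $L_p$ has rank two.

Let $p,p'$ be linearly independent. We claim that
\begin{equation}\label{ker}
\ker L_p\not\subset\ker L_{p'} .
\end{equation}
To see this, take
\[
Q(x,y,z)=(p\cdot x)(p\cdot y)(p'\cdot z)+(p\cdot x)(p'\cdot y)(p\cdot z)
+(p'\cdot x)(p\cdot y)(p\cdot z).
\]
Then $Q(p,\cdot,\cdot)$ vanishes on $p^\perp$. On $p'^\perp$ we have
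$Q(p',y,z)=|p'|^2(p\cdot y)(p\cdot z)$. This form has rank one, so its traceless
part is not zero.

Condition \eqref{nonres} fails for $p,p'$ exactly when one of the eight
functions
\[
\Phi(c)=\ell_p(c)+\ell_{p'}(c)-\ell_{p+p'}(c)
\pm|L_pc|\pm|L_{p'}c|\pm|L_{p+p'}c|
\]
vanishes. Each $\Phi$ is continuous, and it is real analytic outside three
subspaces of codimension two. The complement of these subspaces is connected.
Hence either $\Phi\equiv0$ or the zeros of $\Phi$ form a null set.

Suppose that $\Phi\equiv0$. Then its even part vanishes, so one of the three
seminorms is the sum of the other two. The kernel of that seminorm is contained
in the other two kernels. This contradicts \eqref{ker}, since $p$, $p'$ and
$p+p'$ are pairwise independent. It remains to discard countably many null sets.
\end{proof}

\section{Investigation of the averaged system}\label{s:inv}

We first record a perturbation lemma whose constants depend only on norms. Its
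proof is the usual subdivision of the time axis; compare \cite{GIP}.

\begin{lemma}\label{l:pert}
Let $T\le\infty$, and let $\G:Z^1_T\to Z_T$ be linear and causal with
$\|\G\|\le2$. For each $y\in Z_T$, the equation
\begin{equation}\label{abs}
u=y+\G(u\otimes u)
\end{equation}
has at most one solution in $Z_T$. For each $R$ there are $\delta,\Gamma>0$,
depending only on $R$, with the following property. If $\|\bar u\|_{Z_T}\le R$
and the residual
\[
r=y+\G(\bar u\otimes\bar u)-\bar u
\]
satisfies $\|r\|_{Z_T}\le\delta$, then \eqref{abs} has a solution with
$\|u-\bar u\|_{Z_T}\le2\Gamma\|r\|_{Z_T}$.
\end{lemma}

\begin{proof}
For disjoint intervals $I_j$, Minkowski's inequality gives
$\sum_j\|1_{I_j}\bar u\|_Z^2\le R^2$. We can therefore divide $(0,T)$ into
$m\le1+64R^2$ consecutive intervals with $\|1_{I_j}\bar u\|_Z\le1/8$.

With respect to this division, the operator $w\mapsto\G(\bar u\odot w)$ is lower
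triangular. By \eqref{prod}, each of its blocks has norm at most $1/2$. So the
equation $w-\G(\bar u\odot w)=h$ can be solved uniquely, one interval after
another. The sums $S_j=\sum_{i\le j}\|1_{I_i}w\|_Z$ satisfy
$S_j\le2S_{j-1}+2\|h\|_Z$. Hence $\|w\|_Z\le\Gamma\|h\|_Z$ with
$\Gamma=2^{2+64R^2}$.

For $w=u-\bar u$, equation \eqref{abs} reads
\[
w-\G(\bar u\odot w)=r+\G(w\otimes w).
\]
If $\|r\|_Z\le\delta=1/(16\Gamma^2)$, this is a contraction problem in the ball
of radius $2\Gamma\|r\|_Z$. Finally, the difference $w$ of two solutions $u,u'$
satisfies $w=\G(\frac12(u+u')\odot w)$, and so it vanishes.
\end{proof}

The second averaging is contained in the next lemma. Put
$\G_\beta\tau=Y_\beta(0,-P\nabla\cdot\tau)$.

\begin{lemma}\label{l:second}
Let $W$ be non-resonant and $\K\subset E$ compact. Put
$\bar v=Y_\beta(u_0,g)$. Then
\[
\omega(\beta):=\sup_{(u_0,g)\in\K}\|\G_\beta(\bar v\otimes\bar v)\|_Z\to0
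\qquad\text{as }\beta\to\infty .
\]
\end{lemma}

\begin{proof}
By \eqref{prod} and \eqref{Ybound}, the maps
$(u_0,g)\mapsto\G_\beta(\bar v\otimes\bar v)$ are Lipschitz on bounded sets,
uniformly in $\beta$. It is therefore enough to prove convergence for fixed
data.

The function $\bar v$ is a superposition of waves
\[
\psi=1_{t>s}\,e^{-(|p|^2+i\beta\mu)(t-s)}\,a\,e^{ip\cdot x},
\]
where $a$ runs through an orthonormal eigenbasis of $\Sigma(p)$ and $\mu$ is the
corresponding eigenvalue. The superposition is a sum over $p$ and $a$ and an
integral over $s$, with an atom at $s=0$. Its coefficients do not depend on
$\beta$. Since $\|\psi\|_Z\le e^{s/2}/|p|$, it converges absolutely, with a
majorant independent of $\beta$. By dominated convergence, it suffices to show
that $\G_\beta(\psi\otimes\psi')\to0$ for two fixed waves $\psi,\psi'$.

If $p$ and $p'$ are parallel, then $a'\cdot(p+p')=0$, and
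$\nabla\cdot(\psi\otimes\psi')=0$. Otherwise put $p''=p+p'$. Consider the
component of $\G_\beta(\psi\otimes\psi')$ along an eigenvector of $\Sigma(p'')$
with eigenvalue $\mu''$. It vanishes for $t\le s_*=\max(s,s')$. For $t>s_*$ its
modulus is a constant independent of $\beta$ times
\[
\Big|\int_{s_*}^te^{-|p''|^2(t-\sigma)-(|p|^2+|p'|^2)\sigma}\,
e^{-i\beta(\mu+\mu'-\mu'')\sigma}\,d\sigma\Big| .
\]
Evaluating the integral and using \eqref{nonres}, we bound this by
$C'e^{-t}/\beta$, where $C'$ depends only on $s$, $s'$, the modes and the
eigenvalues. The norm in $Z$ is thus $O(1/\beta)$.
\end{proof}

\section{Averaging of the noise}\label{s:noise}

Here we show that the second-order average of a mean-zero noise can be any
prescribed steady force. Given $T>0$ and fields $\varphi_j$, put
\[
z(t)=\sum_{j=1}^J\int_0^{\min(t,T)}e^{(t-s)\Delta}\varphi_j\,dB_j(s).
\]

\begin{lemma}\label{l:noise}
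Let $f$ be a real, divergence-free trigonometric polynomial with zero mean, and
let $T>0$. There is a trigonometric polynomial $\tau_f$ with
$f=-P\nabla\cdot\tau_f$. For each $M\in\mathbb N$ there are real,
divergence-free trigonometric polynomials $\varphi_1,\dots,\varphi_J$, all of
whose frequencies have modulus at least $M$, such that
\[
\sup_M\EE\|z\|_Z<\infty,\qquad
\lim_{M\to\infty}\EE\big\|\D\big(z\otimes z-1_{(0,T)}\tau_f\big)\big\|_Z=0 .
\]
The number $J$ does not exceed the number of frequencies of $f$.
\end{lemma}

\begin{proof}
Expand each coefficient $\hat f(q)$ in an integer basis of $q^\perp$. This gives
\[
f=\sum_{j=1}^J\rho_jn_j\cos(q_j\cdot x+\theta_j),\qquad
n_j,q_j\in\Z^3\setminus\{0\},\quad n_j\cdot q_j=0 .
\]
Put $a_j=-2\rho_j/|q_j|^2$ and
\[
\tau_f=\tfrac12\sum_ja_j\,(n_j\odot q_j)\sin(q_j\cdot x+\theta_j).
\]
Then $-\nabla\cdot\tau_f=f$. Using the vector product in $\R^3$, define
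$k_j'=M\,q_j\times n_j$ and $k_j=k_j'+q_j$. Set
\begin{equation}\label{phi}
\varphi_j=\sqrt2\,|k_j|\,a_jn_j\sin(k_j\cdot x+\theta_j)
+\sqrt2\,|k_j'|\,q_j\cos(k_j'\cdot x).
\end{equation}
These fields are divergence-free, and $|k_j|\ge|k_j'|\ge M$. We have
\[
z=\sum_j\big[\xi_j\,a_jn_j\sin(k_j\cdot x+\theta_j)
+\xi_j'\,q_j\cos(k_j'\cdot x)\big],\qquad
\xi_j=\sqrt2\,|k_j|\int_0^{\min(t,T)}e^{-|k_j|^2(t-s)}dB_j(s),
\]
and $\xi_j'$ is defined in the same way with $k_j'$.

The processes $\xi_j,\xi_j'$ are centered and jointly Gaussian, with variances
at most one. On $[0,T]$ all their covariances are bounded by $e^{-M^2|t-s|}$.
After time $T$ they decay at a rate of at least $M^2$. It follows that
$\EE\|z\|_Z$ is bounded and that
$\EE\|1_{t>T}\,z\otimes z\|_{Z^1}=O(M^{-2})$. By \eqref{Ybound}, it remains to
consider $z\otimes z$ on $(0,T)$.

\emph{The fluctuation.}
The field $z\otimes z-\EE(z\otimes z)$ is a sum of a fixed number of terms
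$\Xi(t)e^{ip\cdot x}$, multiplied by matrices bounded independently of $M$. Each
$\Xi$ is a centered product of two of the Gaussian processes. Wick's formula
gives $|\EE\,\Xi(s)\Xi(s')|\le2e^{-2M^2|s-s'|}$. For every $p\ne0$, Young's
inequality then yields
\[
\EE\Big|\int_0^{\min(t,T)}|p|e^{-|p|^2(t-s)}\Xi(s)\,ds\Big|^2
\le M^{-2}e^{-2(t-T)_+}.
\]
So the image of the fluctuation under $\D$ has expected norm $O(1/M)$ in $Z$.

\emph{The mean.}
Terms with different indices $j$ are independent and contribute nothing to
$\EE(z\otimes z)$. Terms constant in $x$ are annihilated by $\D$. Terms with the
frequencies $\pm2k_j$, $\pm2k_j'$ and $\pm(k_j+k_j')$ contribute $O(1/M)$, by
\eqref{gain}. What is left is $\tau_f$, with its $j$th summand multiplied by
\[
\EE\,\xi_j\xi_j'=\frac{2|k_j||k_j'|}{|k_j|^2+|k_j'|^2}
\big(1-e^{-(|k_j|^2+|k_j'|^2)t}\big).
\]
This factor tends to one in $L^1(0,T)$, and \eqref{Ybound} completes the proof.
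\end{proof}

\section{Proofs of theorems}\label{s:proofs}

\subsection{Steady case}

Put $\G_U\tau=Y_U(0,-P\nabla\cdot\tau)$. The field $U$ is a steady solution for
the force \eqref{steady}. Hence $u=U+v$ solves \eqref{mild} if and only if
\begin{equation}\label{veq}
v=Y_U(u_0-U,g)+\G_U(v\otimes v).
\end{equation}
Note that $\|U\|_{-1}\le C\eps\le C\vartheta$. For small $\vartheta$,
Proposition~\ref{p:av} gives $\|Y_U\|\le2$, so Lemma~\ref{l:pert} applies to
$\G_U$.

\begin{proof}[Proof of Theorem~\ref{t:main}]
Non-resonant profiles exist by Lemma~\ref{l:nonres}. Let $R$ bound the norms of
the elements of $\K$, and take $c_1\ge1$. Under \eqref{window} we have
\[
\beta\ge c_1^3,\qquad \vartheta\le4\beta^2\eps=4\gamma^7/N^5\le4c_2^7 .
\]
We use $\bar v=Y_\beta(u_0,g)$ as an approximate solution of \eqref{veq}. It
satisfies $\|\bar v\|_Z\le R$, and its residual is
\[
r=(Y_U-Y_\beta)(u_0,g)-Y_U(U,0)+(\G_U-\G_\beta)(\bar v\otimes\bar v)
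+\G_\beta(\bar v\otimes\bar v).
\]
Proposition~\ref{p:av} and \eqref{prod} give
\[
\|r\|_Z\le C\vartheta(1+R+R^2)+\omega(\beta).
\]
By Lemma~\ref{l:second}, we can choose $c_1$ large and $c_2$ small so that
$\|r\|_Z\le\min(\delta,\eta/(2\Gamma))$ on $\K$. Here $\delta$ and $\Gamma$ are
the constants of Lemma~\ref{l:pert}, which depend only on $R$. That lemma, with
$T=\infty$, gives a solution $v\in Z$ and the first estimate in \eqref{concl}.

For the second estimate we write
\[
v=Y_0(u_0-U,g)+\D(U\odot v+v\otimes v).
\]
The operator $e^{t\Delta}$ has norm at most $e^{-t}$ on $X^{-1}$. With the
Cauchy--Schwarz inequality this yields
\[
e^{t/2}\|v(t)\|_{-1}\le R+\|U\|_{-1}+2\|U\|_0\|v\|_Z+\|v\|_Z^2 .
\]
Since $\|v\|_Z\le R+\eta$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:main}]
For $s>1/2$ the series $\sum_{p\ne0}|p|^{-2-2s}$ converges. Hence closed balls
of $H^s$ are compact in $X^{-1}$, and $L^2(0,T;H^{s+1})\subset Z_T$. Apply
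Theorem~\ref{t:main} with $\gamma=c_1N^{2/3}$ and large $N$. Then
\[
\|f\|_{-\sigma}\le C\gamma N^{2-\sigma}=Cc_1N^{8/3-\sigma}<\eta .
\]

We use the classical local theory \cite{RRS}. For $u_0\in H^s$ and a smooth
force there is a maximal strong solution in
$C([0,T^*);H^s)\cap L^2_{\rm loc}([0,T^*);H^{s+1})$. It is smooth for $t>0$, and
$T^*<\infty$ implies $\int_0^{T^*}\|u\|_{L^\infty}^2dt=\infty$. By uniqueness in
$Z_T$, this solution coincides with the global regular solution. The integral is
therefore finite on bounded intervals, and $T^*=\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:limit}]
We have $\beta\to\beta_0$ and $\eps=(\beta/N)^{1/3}\to0$, so $\vartheta\to0$.
The inequality
\[
|e^{-i\beta t\Sigma(p)}-e^{-i\beta_0t\Sigma(p)}|\le C|\beta-\beta_0|\,t|p|
\]
gives $\|Y_\beta-Y_{\beta_0}\|_{E\to Z}\le C|\beta-\beta_0|$. By
Proposition~\ref{p:av}, $Y_U\to Y_{\beta_0}$ in operator norm. The given
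solution satisfies $v=Y_{\beta_0}(u_0,g)+\G_{\beta_0}(v\otimes v)$. Its residual
in \eqref{veq} therefore tends to zero in $Z_T$, and Lemma~\ref{l:pert} applies.
\end{proof}

\subsection{Random case}

\begin{proof}[Proof of Theorem~\ref{t:noise}]
Lemma~\ref{l:pert}, with $\bar u=0$ and $\G=\D$, gives a number $\delta_0>0$
such that data of norm at most $\delta_0$ in $E$ have a solution in $Z$ when
$f=0$. Let $R$ bound the norms in $\K$. Fix a non-resonant profile once and for
all. Choose a force $f$ of the form \eqref{steady} by Theorem~\ref{t:main}, with
$N$ so large that $\|U\|_{-1}\le\delta_0/2$. The number of frequencies of $f$ is
bounded in terms of the profile alone. Choose $T_0$ with
$(C_*+R)e^{-T_0/2}\le\delta_0/2$. It suffices to prove statement 2 for
$T\ge T_0$, because statement 1 follows by restriction in time.

Switch the force $f$ off at time $T$. By \eqref{concl}, the new data
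$(u(T),g(T+\cdot))$ have norm at most $\delta_0$. So for each $(u_0,g)\in\K$
there is a solution $\bar u\in Z$ of
\[
\bar u=Y_0(u_0,g)+\D(1_{(0,T)}\tau_f)+\D(\bar u\otimes\bar u),
\]
with $\tau_f$ from Lemma~\ref{l:noise}. By Lemma~\ref{l:pert}, $\bar u$ depends
continuously on the data. These solutions therefore form a compact set
$\mathcal U\subset Z$.

Take the noise of Lemma~\ref{l:noise}. The equation to be solved is
\[
u=Y_0(u_0,g)+z+\D(u\otimes u).
\]
The approximate solution $\bar u+z$ has the residual
\begin{equation}\label{res}
r=\D\big(z\otimes z-1_{(0,T)}\tau_f\big)+\D(z\odot\bar u).
\end{equation}
We claim that there are deterministic numbers $\epsilon_M\to0$ such that
\begin{equation}\label{cross}
\sup_{\bar u\in\mathcal U}\|\D(z\odot\bar u)\|_Z\le\epsilon_M\|z\|_Z .
\end{equation}
Indeed, let $\zeta>0$. The set $\mathcal U$ has a finite $\zeta$-net of
trigonometric polynomials $\tilde u$ whose coefficients are bounded functions of
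time. Let $L$ bound their frequencies. Then
$\|z\odot\tilde u\|_Z\le C_\zeta\|z\|_Z$, and all frequencies of
$z\odot\tilde u$ have modulus at least $M-L$. By \eqref{prod}, \eqref{Ybound}
and \eqref{gain}, for $M>L$ the left side of \eqref{cross} is at most
\[
\Big(2\zeta+\frac{2C_\zeta}{M-L}\Big)\|z\|_Z .
\]
This proves the claim.

By Lemma~\ref{l:noise} and Markov's inequality, there is $R'$ independent of $M$
such that $\|z\|_Z\le R'$ with probability at least $1-\eta/2$. Let $\delta$ be
the constant of Lemma~\ref{l:pert} for the radius
$R'+\max_{\mathcal U}\|\bar u\|_Z$. For all large $M$ we have
$\epsilon_MR'\le\delta/2$. Also, the first term in \eqref{res} has norm at most
$\delta/2$ with probability at least $1-\eta/2$.

The intersection of these two events is defined in terms of $z$ alone, and it
has probability at least $1-\eta$. On it, $\|r\|_Z\le\delta$ for all data in
$\K$. Lemma~\ref{l:pert} then gives a solution $u\in Z$ for all these data.
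\end{proof}

\section{Example 1}\label{s:ex1}

Two simple profiles show why $W$ has to be chosen with care.

Suppose first that $W(-x)=-W(x)$, as for the Kolmogorov flow
$W=(\sin x_2,0,0)$. All coefficients $W_\kappa$ are then imaginary, and so is
every term of \eqref{alpha}. Since $\alpha$ is real, $\alpha=0$. By
Theorem~\ref{t:limit}, such a force has no effect on $u-U$ in the limit, for any
intensity $\gamma=O(N^{2/3})$.

Next take the single planar triad $W_0$ from \eqref{W0}, and let $p=(1,0,1)$.
Use the basis $e_2$, $(-1,0,1)/\sqrt2$ of $p^\perp$. Formula \eqref{a0} gives
\[
\Sigma(p)=\frac{32}{125\sqrt2}\begin{pmatrix}0&-3\\8&0\end{pmatrix}.
\]
This profile is not dispersive. The averaged equation \eqref{lin} has the growth
rate $\frac{32}{125}\sqrt{12}\,\beta-2$ on this mode, which is positive for
large $\beta$. The second triad in Lemma~\ref{l:triad} cancels the antisymmetric
part that causes this growth.

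\section{Example 2}\label{s:ex2}

Consider the Taylor--Green data
\[
u_0=a\,(\sin x_1\cos x_2\cos x_3,\ -\cos x_1\sin x_2\cos x_3,\ 0),
\qquad |a|\le R,\qquad g=0 .
\]
They form a compact set, so one steady force serves all these amplitudes. All
frequencies of $u_0$ satisfy $|p|^2=3$. Hence
$\|Y_\beta(u_0,0)(t)\|_{L^2}=e^{-3t}\|u_0\|_{L^2}$ for every $\beta$. With the
normalized measure on the torus, \eqref{concl} gives
\[
\int_0^\infty e^{t}\Big(\|u(t)-U\|_{L^2}-e^{-3t}\|u_0\|_{L^2}\Big)^2dt\le\eta^2 .
\]
However large $R$ is, the disturbance $u-U$ loses its energy as a Stokes flow
would, up to the prescribed error.

To obtain the noise of Theorem~\ref{t:noise}, one replaces each Fourier
component of this steady force by a field of the form \eqref{phi}. For instance,
a component $\rho\,e_2\cos x_1$ is replaced by
\[
\sqrt2\,\Big[M e_1\cos(Mx_3)-2\rho\sqrt{M^2+1}\;e_2\sin(x_1+Mx_3)\Big]\dot B(t)
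\]
with large $M$.

\end{document}
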